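\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
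\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hAd}{\widehat{\Ad}}

\begin{document}

\title[Homology vanishing and the twisted Verlinde formula]{Homology vanishing and the Verlinde formula for arbitrary $\Gamma$-curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite group $\Gamma$ act on a simple Lie algebra $\fg$ and, faithfully, on a smooth projective curve. We determine the homology of the Lie algebra of equivariant $\fg$-valued functions on the punctured curve, with coefficients in any tensor product of integrable highest weight modules of one level and irreducible evaluation modules. In genus zero this proves the twisted analogue of Teleman's vanishing theorem conjectured by Hong and Kumar, for every automorphism of finite order and any number of points. We then compute the dimension of twisted conformal blocks with no hypothesis on $\Gamma$, on its action or on the ramification. The formula involves an element of the center of the simply-connected group, which cannot be omitted in general.
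\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Verlinde formula gives the dimension of the space of conformal blocks of a simple Lie algebra $\fg$ on a pointed curve (cf.\ \cite{Ku2}). Its proof for general $\fg$ uses Teleman's vanishing theorem for the homology of $t^{-1}\fg[t^{-1}]$ \cite{T1}. Teleman later extended that theorem to a Borel--Weil--Bott theorem on curves of any genus \cite{T2}.

When a finite group $\Gamma$ acts both on $\fg$ and on a curve $\Sigma$, one obtains the twisted conformal blocks studied by Hong and Kumar in \cite{HK1}. In \cite[Theorem 6.9]{HK2} they state a formula for the dimension of these spaces under four hypotheses. The first is a conjectural twisted form of Teleman's theorem \cite[Conjecture 5.6]{HK2}. The others are that all ramified orbits are marked, that the image of $\Gamma$ in $\Out(\fg)$ is cyclic, and that the outer ramification types occur in inverse pairs. In \cite{HK3} they obtained a partial vanishing theorem. It excludes triality, and it imposes a bound on the weights of the evaluation modules which they point out is not optimal.

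This paper removes all four hypotheses. Our first main result, Theorem \ref{homology}, computes the homology of $\fa=\fg[\Sigma\setminus\Gamma\cdot\vec p\,]^\Gamma$ for every smooth pointed $\Gamma$-curve $(\Sigma,\vec p)$ and every action on $\fg$. If $\sM$ is a tensor product of integrable modules of level $c$ and of evaluation modules with weights of level $c$, it says that
\[
H_q(\fa,\sM)\simeq H_q(\fa,\bC)\otimes \sM_\fa\qquad\text{for all } q .
\]
For other evaluation modules the homology is zero, or is of this form with a shift in degree. The conjecture of Hong and Kumar follows in Corollary \ref{conjecture}, for all automorphisms of finite order and any number of points in any position.

Our second main result, Theorem \ref{dimension}, is the unconditional formula
\[
\dim\sV_{\Sigma,\Gamma,\phi}(\vec p,\vec\lambda)=\sum_{\mu\in D_c^\Gamma}\mu(z)\,S_0(\mu)^{2-2\bar g-n}\prod_{i=1}^nS^{\tau_i}_{\bar\lambda_i}(\mu),
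\]
together with a criterion for the space to vanish because of an unmarked ramified point. Here $z$ is an explicit central element of the simply-connected group $G$, the obstruction to lifting the monodromy. The factor $\mu(z)$ is absent from \cite[Theorem 3.3, Corollary 3.4 and Theorem 6.9]{HK2}, and those statements need to be corrected by it: see Example \ref{example}. We do not use them.

In Section 3 we prove that dominant line bundles on the moduli stack of parahoric bundles have no higher cohomology. We add many auxiliary marked points, which pushes the non-stable locus into arbitrarily high codimension, and then apply Kodaira vanishing. Vanishing theorems of Kodaira type are used on such moduli spaces in \cite{NR,T3}, and auxiliary parabolic points appear for vector bundles in \cite{SZ}. In Section 4 we pass to Lie algebra homology by a van Est spectral sequence, running the argument of \cite{T2} in the opposite direction. Sections 5 and 6 derive the dimension formula.

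Deshpande and Mukhopadhyay \cite{DM} proved a Verlinde formula by categorical methods, assuming that $\Gamma$ preserves a Borel subalgebra and that all ramified orbits are marked. It contains our Proposition \ref{diagram}, of which we give a short independent proof. They conjectured that a formula of the same shape, possibly involving $2$-cocycles, holds without the Borel subalgebra \cite[Remark 1.3]{DM}. Theorem \ref{dimension} confirms this. On the moduli stack, global sections were identified with twisted conformal blocks in \cite{HK1,DH,BP}. Balaji and Pandey \cite{BP} also obtain Borel--Weil--Bott statements by reduction to \cite{T2} through Hecke correspondences, so that the generically split case of Theorem \ref{vanishing} is known. Our proof of that theorem does not use \cite{T1,T2}.

\section{Preliminaries}

\subsection{Kac--Moody theory}
We work over $\bC$. Let $G$ be the simply-connected group with Lie algebra $\fg$, let $Z$ be its center and put $G_{\rm ad}=G/Z$. We use the normalized invariant form $\la\,,\ra$ to identify Cartan subalgebras with their duals. The dual Coxeter number is $\check h$.

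Let $\gamma\in\Aut(\fg)$ satisfy $\gamma^m=1$, and put $\epsilon=e^{2\pi\ii/m}$, $\cK=\bC((t))$, $\cO=\bC[[t]]$. The twisted affine algebra $\hat L(\fg,\gamma)$ is the extension of $\fg(\cK)^\gamma=\{x: x(\epsilon t)=\gamma x(t)\}$ by $\bC C$ with cocycle $\frac1m\Res\la dx,y\ra$. Replacing $m$ by a multiple does not change it. Fix a Borel subalgebra and a Cartan subalgebra $\ft$ of $\fg^\gamma$. A \emph{weight} is a linear form $(\lambda,c)$ on $\ft\oplus\bC C$, and $c$ is its \emph{level}. The real root vectors have the form $e_\alpha t^j$ with $0\ne\alpha\in\ft^*$, and the value of $(\lambda,c)$ on the corresponding coroot is
\begin{equation}\label{coroot}
\frac{2}{\la\alpha,\alpha\ra}\Big(\la\lambda,\alpha\ra+\frac{cj}{m}\Big).
\end{equation}
Let $D_{c,\gamma}$ be the set of $\lambda$ such that $(\lambda,c)$ is dominant integral, and let $D_c=D_{c,1}$. We write $\sH_c(\lambda)$ for the integrable highest weight module and $V(\lambda)$ for the finite dimensional irreducible $\fg^\gamma$-module. The weight $\hat\rho$ takes the value $1$ on all simple coroots and has level $\check h$. The affine Weyl group acts by $w\star\Lambda=w(\Lambda+\hat\rho)-\hat\rho$.

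\subsection{Twisted conformal blocks}\label{setup}
Let $\phi:\Gamma\to\Aut(\fg)$ be a homomorphism from a finite group, which acts faithfully on a smooth connected projective curve $\Sigma$. Let $\bar g$ be the genus of $\bar\Sigma=\Sigma/\Gamma$. Take points $p_1,\dots,p_n$ in distinct orbits such that \emph{every ramified point lies in one of these orbits}. The stabilizer of $p_i$ has order $m_i$. Its generator $\gamma_i$ acting on the tangent space by $e^{2\pi\ii/m_i}$ is the \emph{ramification type}.

Fix $1\le s\le n$ and a level $c>0$, and put $\vec p=(p_1,\dots,p_s)$. Take $\lambda_i\in D_{c,\gamma_i}$ for $i\le s$, and arbitrary finite dimensional irreducible $\fg^{\gamma_i}$-modules $V(\lambda_i)$ for $i>s$. The Lie algebra $\fa_s=\fg[\Sigma\setminus\Gamma\cdot\vec p\,]^\Gamma$ acts, by Laurent expansion and by evaluation, on
\begin{equation}\label{module}
\sM=\bigotimes_{i\le s}\sH_c(\lambda_i)\otimes\bigotimes_{i>s}V(\lambda_i)_{p_i}.
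\end{equation}
If $\lambda_i=0$ for all $i>s$, then $\sM_{\fa_s}$ is the space of twisted covacua $\sV_{\Sigma,\Gamma,\phi}(\vec p,\vec\lambda)$. So our assumption on $p_1,\dots,p_n$ puts no restriction on $\vec p$. When $s=n$ we abbreviate this space to $\sV(\lambda_1,\dots,\lambda_n)$.

\subsection{Parahoric bundles}
Let $\cG$ be the group scheme on $\bar\Sigma$ of $\Gamma$-equivariant maps to $G$. Let $I_i\subset G(\cO)^{\gamma_i}$ be the Iwahori subgroup over the chosen Borel subgroup $B_i\subset G^{\gamma_i}$, and let $\Fl_i=G(\cK)^{\gamma_i}/I_i$. Denote by $\cB$ the stack of $\cG$-torsors with a reduction to $I_i$ at the image of each $p_i$, $1\le i\le n$. Put
\[
\Xi_s=\mathrm{Mor}_\Gamma(\Sigma\setminus\Gamma\cdot\vec p,\,G),\qquad \cZ_s=\prod_{i\le s}\Fl_i\times\prod_{i>s}G^{\gamma_i}/B_i\ \subset\ \cZ_n .
\]
We use the following results.
\begin{enumerate}
\item[(P1)] The stack $\cB$ is smooth and connected, with affine diagonal. The natural map $\cZ_s\to\cB$ is a $\Xi_s$-torsor, locally trivial in the \'etale topology \cite{He}.
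\item[(P2)] The ind-group $\Xi_s$ is irreducible and reduced \cite[Theorem 9.5, Corollary 11.5]{HK1}. Its Lie algebra is $\fa_s$.
\item[(P3)] The ind-scheme $\Fl_i$ is reduced and is the Kac--Moody flag variety. Its line bundles $L(\Lambda)$ correspond to integral weights, through their degrees on the Schubert curves \cite{PR}. For dominant $\Lambda=(\lambda,c)$ the bundle $L(\Lambda)$ has no higher cohomology on Schubert varieties, and its space of sections on $\Fl_i$ is $\sH_c(\lambda)^*$ \cite[Chapter VIII]{Ku1}.
\item[(P4)] The action of $\hat L(\fg,\gamma)$ on $\sH_c(\lambda)$ integrates to a projective action of $G(\cK)^\gamma$ \cite[Proposition 10.2, Theorem 10.3]{HK1}.
\end{enumerate}

\begin{lemma}[cf.\ \cite{DH}]\label{weights}
The pull-back to $\cZ_n$ of a line bundle $\cL$ on $\cB$ is $\boxtimes L(\Lambda_i)$, for integral weights $\Lambda_i$ of one level. These \emph{weights of $\cL$} determine $\cL$. The action of $\fa_n$ on the pull-back is the one given by Laurent expansion.
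\end{lemma}
\begin{proof}
The levels agree by \cite[Proposition 4.1]{Zh}. Hence Laurent expansion defines an action of $\fa_n$, by the residue theorem. Regular functions on $\cZ_n$ are constant, so two linearizations for $\fa_n$ or $\Xi_n$ differ by a character. Now $\fa_n$ is perfect, because it consists of the sections of a bundle of simple Lie algebras over an affine curve. By (P2), $\Xi_n$ has no nontrivial character either.
\end{proof}

Enlarging $I_i$ to the minimal parahoric subgroup of a simple affine root $\beta$ makes $\cB$ a $\bP^1$-bundle over another smooth stack. Its fibers include the Schubert curve of $\beta$. Its relative tangent bundle has weight $\beta$ at $p_i$ and weight $0$ at the other points. Consequently the canonical bundle $K$ of $\cB$ has degree $-2$ on every Schubert curve, so
\begin{equation}\label{canonical}
\text{all weights of $K^{-1}$ are equal to $2\hat\rho$.}
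\end{equation}

\section{Vanishing of cohomology on the moduli stack}

\subsection{A key lemma}
Let a reductive group $H$ act on a smooth irreducible variety $R$ with a projective good quotient $X$. Let $R^{st}$ be the open set of points with closed orbit and finite stabilizer. It is the preimage of an open set $X^{st}\subset X$.

\begin{lemma}\label{key}
Let $\cA$ be an $H$-linearized line bundle on $R$, a positive power of which is pulled back from an ample bundle on $X$. Suppose that $X^{st}$ is nonempty and that its complement has codimension at least $d\ge2$. Then $H^q([R^{st}/H],K\otimes\cA)$ is finite dimensional for $q=0$ and vanishes for $0<q\le d-2$.
\end{lemma}
\begin{proof}
Let $\cA^a$ be the pull-back of a very ample bundle, and take general sections $f_0,\dots,f_r$ of the latter with no common zero. By Bertini's theorem their divisors on $R$ are smooth and cross normally. Hence
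\[
R_1=\{(x,u_0,\dots,u_r): x\in R,\ u_j\in\cA_x,\ u_j^a=f_j(x)\}
\]
is smooth, and is finite and flat over $R$. Its good quotient $X_1$ is finite over $X$ and has rational singularities \cite{Bo}. The invariant sections $u_j$ generate $\cA$ on $R_1$, so $\cA$ descends to an ample line bundle $A_1$ on $X_1$. By Grauert--Riemenschneider vanishing, $\omega_{X_1}\otimes A_1$ has no higher cohomology. This sheaf is Cohen--Macaulay. Its cohomology in degrees $\le d-2$ is therefore unchanged by restriction to the preimage $X_1^{st}$ of $X^{st}$.

Let $R_1^{st}$ be the preimage of $R^{st}$. The smooth Deligne--Mumford stack $[R_1^{st}/H]$ has coarse space $X_1^{st}$. The direct image of its canonical bundle is $\omega_{X_1^{st}}$, since the dualizing sheaf of a finite quotient consists of the invariant top forms. So the lemma holds on $[R_1^{st}/H]$. Pull-back and trace of top forms make the cohomology on $[R^{st}/H]$ a direct summand of the cohomology there.
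\end{proof}

\subsection{Passing to a larger cover}
Let $Y\to\bar\Sigma$ be a connected Galois cover which factors through $\Sigma$. Its group $\Gamma'$ acts on $G$ through $\phi$. A \emph{$(\Gamma',G)$-bundle} is a $G$-bundle on $Y$ with a compatible action of $\Gamma'$. Put $\mathcal D=\det R\Gamma(Y,\ad E)^{-1}$. The next proposition adapts a construction of Balaji and Seshadri \cite{BS}.

\begin{proposition}\label{cover}
Let $n\ge3$, and let $\cA$ be a line bundle on $\cB$ whose weights $(l\theta_i,l)$ are strictly dominant. There is a cover $Y$ of genus at least $2$, branched only over the marked points, such that $\cB$ is isomorphic to an open and closed substack of the stack of $(\Gamma',G)$-bundles and the following hold.
\begin{enumerate}
\item The bundles $\cA$ and $\mathcal D$ have a common positive power.
\item If $\gamma_i=1$ and $y\in Y$ lies over $p_i$, then a generator of $\Gamma'_y$ acts on $(\ad E)_y$ by a conjugate of $\exp(2\pi\ii\ad\theta_i)$.
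\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{coroot}, the elements $\theta_i\in\ft_i$ are rational, and
\begin{equation}\label{alcove}
\alpha(\theta_i)+j/m_i>0\quad\text{for every positive real root vector } e_\alpha t^j .
\end{equation}
Choose $e\ge4$ divisible by all $m_i$ such that every $e\theta_i$ is a cocharacter of $G$. The abelian cover defined by $H_1(\bar\Sigma\setminus\{\text{marked points}\},\bZ/e)$ has ramification index $e$ at each marked point. So does its compositum $Y$ with $\Sigma$, and $Y$ has genus at least $2$.

Let $y$ lie over $p_i$, with local parameter $u$ satisfying $u^{e/m_i}=t$. The point $o_i=[u^{-e\theta_i}]$ of the affine Grassmannian $\mathrm{Gr}_y$ of $G$ is fixed by $\Gamma'_y$. Modifying the trivial bundle by these points and their $\Gamma'$-translates gives a $(\Gamma',G)$-bundle $E_0$ satisfying (2). A root vector $e_\alpha t^j$ fixes $o_i$ exactly when $\alpha(\theta_i)+j/m_i\ge0$. By \eqref{alcove}, the stabilizer of $o_i$ in $G(\cK)^{\gamma_i}$ contains $I_i$ and no negative simple root subgroup, so it equals $I_i$. Thus $\cB$ is the stack of torsors under the smooth group scheme of equivariant automorphisms of $E_0$. By \cite[Theorem 3.2]{D}, this is the stack of $(\Gamma',G)$-bundles with the same local types as $E_0$. The local type is locally constant in families, so this substack is open and closed.

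On a product of affine Grassmannians, $\mathcal D$ restricts to $\cO(2\check h)$ on each factor \cite{KNR}. The inclusion of $\hat L(\fg,\gamma_i)$ in the untwisted affine algebra at $y$ sends $C$ to $eC$. In the basic representation, the line corresponding to $o_i$ therefore has weight $(e\theta_i,e)$. So $\cO(1)$ pulls back to $L(e\theta_i,e)$ on $\Fl_i$. There are $|\Gamma'|/e$ points in the orbit of $y$, hence the weights of $\mathcal D$ are $2\check h|\Gamma'|(\theta_i,1)$. Lemma \ref{weights} gives (1).
\end{proof}

Let $\cB^{ss}\subset\cB$ be the open substack where the underlying $G$-bundle on $Y$ is semistable.

\begin{proposition}\label{git}
If $\cB^{ss}$ is nonempty, then $\cB^{ss}=[R/H]$, where $R$ is smooth and irreducible, $H$ is reductive, and there is a projective good quotient $R\to X$. A positive power of $\cA$ is pulled back from an ample bundle on $X$.
\end{proposition}
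\begin{proof}
Fix a faithful representation $V$ of $G\rtimes\Gamma'$ and a $\Gamma'$-stable divisor $D$ on $Y$ of large degree. Let $R_0$ be the smooth variety of semistable $G$-bundles $E$ together with a basis of $H^0(Y,E(V)(D))$. Let $H_0$ be the general linear group which changes the basis. The good quotient $X_0$ of $R_0$ is the projective moduli space of semistable $G$-bundles, and a power of $\mathcal D$ descends to an ample bundle on it (cf.\ \cite{KNR,Ku2}).

The group $\Gamma'$ acts on $R_0$ by transport of structure and commutes with $H_0$. For $x\in R_0$, a $(\Gamma',G)$-structure on the underlying bundle is the same as a homomorphism $\varrho:\Gamma'\to H_0$ whose graph $\Gamma_\varrho\subset\Gamma'\times H_0$ fixes $x$. The conjugacy class of $\varrho$ is locally constant in families. Since $\cB$ is irreducible, $\cB^{ss}=[R/H]$, where $H$ is the centralizer of one $\varrho$ in $H_0$ and $R$ is a component of the smooth fixed locus $R_0^{\Gamma_\varrho}$.

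Luna's theorem \cite{Lu} says that, for reductive groups $J\subset J'$ and an affine $J'$-variety $U$, the map $U^J/\!/N_{J'}(J)\to U/\!/J'$ is finite. Apply it to $\Gamma_\varrho\subset\Gamma'\times H_0$ over an affine covering of $X_0/\Gamma'$. As $H$ has finite index in the normalizer of $\Gamma_\varrho$, the quotient $X=R/\!/H$ is finite over $X_0$. Now use Proposition \ref{cover}(1).
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{vanishing}
Let $\cL$ be a line bundle on $\cB$ with dominant weights of level $c\ge0$. Then $H^0(\cB,\cL)$ is finite dimensional and $H^q(\cB,\cL)=0$ for $q>0$.
\end{theorem}
\begin{proof}
Add $b$ unramified marked points, where $b$ is large. This replaces $\cB$ by a bundle over it with fiber a product of flag varieties, so it does not change the cohomology of $\cL$. The weights of $\cL$ at the new points are $(0,c)$. By \eqref{canonical}, $\cA=\cL\otimes K^{-1}$ has strictly dominant weights, and we apply Proposition \ref{cover} to it. At each new point $\theta_i$ equals $\theta=2\rho/(c+2\check h)$. Let $\delta>0$ be the least distance from $\alpha(\theta)$ to $\bZ$, over all roots $\alpha$ of $\fg$. It does not depend on $b$.

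Call $E\in\cB$ \emph{bad} if $\ad E$ has a $\Gamma'$-stable subbundle $\fp$ of degree $\ge0$ whose fibers are proper parabolic subalgebras.

\smallskip
\emph{Step 1: the bad locus has codimension at least $b\delta-1$.} Let $Q=\ad E/\fp$, of rank $r\ge1$ and degree $\le0$. Let $Q_0$ be its invariant direct image on $\bar\Sigma$. The pull-back of $Q_0$ is a subsheaf of $Q$ of finite colength. Its elementary divisors at $y\in Y$ are $u^{a_1},\dots,u^{a_r}$, where $0\le a_j<e$ and the $e^{2\pi\ii a_j/e}$ are, up to inversion, the eigenvalues of the ramification type on $Q_y$.

Over a new point, the ramification type acts on $(\ad E)_y$ as a regular semisimple element. This element normalizes $\fp_y$, so its centralizer lies in $\fp_y$. The eigenvalues on $Q_y$ are thus of the form $e^{2\pi\ii\alpha(\theta)}$, and $a_j/e\ge\delta$. It follows that $\deg Q_0\le -rb\delta$. By Riemann--Roch,
\begin{equation}\label{h1}
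\dim H^1(Y,Q)^{\Gamma'}=\dim H^1(\bar\Sigma,Q_0)\ge r(b\delta+\bar g-1)\ge b\delta-1 .
\end{equation}

Let $U\to\cB$ be a smooth map from a variety. The pairs $(x,\fp)$ with $x\in U$ are parametrized by countably many smooth varieties, locally closed in relative Quot schemes. The composite
\[
T_xU\to H^1(Y,\ad E)^{\Gamma'}\to H^1(Y,Q)^{\Gamma'}
\]
is surjective. It kills every tangent vector along which $\fp$ deforms, since the class of such a deformation comes from $H^1(Y,\fp)$. By \eqref{h1} and generic smoothness, each parameter variety has image of codimension at least $b\delta-1$ in $U$. As $\bC$ is uncountable, the same bound holds for any closed set of bad points.

\smallskip
\emph{Step 2: every point outside $[R^{st}/H]$ is bad.} If $E$ is not semistable, take for $\fp$ the part of slope $\ge0$ in the Harder--Narasimhan filtration of $\ad E$. It is a proper parabolic subalgebra bundle \cite[\S10]{AB}, and it is $\Gamma'$-stable by uniqueness. In particular $\cB^{ss}$ is nonempty by Step 1, and Proposition \ref{git} applies.

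Let $E$ come from $x\in R\setminus R^{st}$. By the Hilbert--Mumford criterion, $x$ has a limit in $R$ under some nontrivial one-parameter subgroup of $H$. This gives a $\mathbb G_m$-equivariant degeneration of $E$ to a semistable $(\Gamma',G)$-bundle $E'$, on which $\mathbb G_m$ acts nontrivially. The associated Rees filtration of $\ad E$ is $\Gamma'$-stable, and its graded Lie algebra bundle is $\ad E'$. Its nonnegative part $\fp$ is a proper parabolic subalgebra bundle. Every graded piece is a direct summand of the semistable bundle $\ad E'$ of degree $0$. Hence $\deg\fp=0$.

\smallskip
\emph{Step 3.} For semistable $E$ we have $\dim H^0(Y,\ad E)\le\dim\fg$. So all $H$-orbits in $R$ have dimension at least $\dim H-\dim\fg$, while $\dim X=\dim R-\dim H$. By Steps 1 and 2, $X\setminus X^{st}$ has codimension at least $b\delta-1-\dim\fg$. Given $q$, choose $b$ so that this number is at least $q+2$. Since $\cB$ is smooth,
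\[
H^q(\cB,\cL)=H^q([R^{st}/H],K\otimes\cA),
\]
and Lemma \ref{key} finishes the proof.
\end{proof}

\begin{corollary}\label{bott}
Let $\cL$ have weights $\Lambda_i$ of level $c\ge0$. If some $\Lambda_i+\hat\rho$ is singular, then $H^*(\cB,\cL)=0$. Otherwise write $\Lambda_i=w_i\star\Lambda_i^+$ with $\Lambda_i^+$ dominant. Then there is a line bundle $\cL^+$ with weights $\Lambda_i^+$. The cohomology of $\cL$ lies in degree $\sum\ell(w_i)$ and is isomorphic to $H^0(\cB,\cL^+)$.
\end{corollary}
\begin{proof}
We follow Demazure \cite{De}. If a line bundle $\mathcal F$ has degree $a\ge-1$ on the fibers of a $\bP^1$-bundle $f$, then $Rf_*\mathcal F\simeq Rf_*(\mathcal F\otimes K_f^{a+1})[1]$, and both sides vanish for $a=-1$. For the $\bP^1$-bundle of a simple root, this twist is the $\star$-action of the simple reflection. Each $\Lambda_i+\hat\rho$ has positive level, so finitely many such steps make it dominant. Then either some degree is $-1$, or Theorem \ref{vanishing} applies.
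\end{proof}

\section{Lie algebra homology}
We keep the notation of Section \ref{setup}, and write $\fa,\Xi,\cZ$ for $\fa_s,\Xi_s,\cZ_s$.

\subsection{Descent of line bundles}
The following lemma extends an argument of Sorger \cite{So}. For $s=n$ and homology in degree zero it is the descent criterion of \cite{DH}.

\begin{lemma}\label{descent}
If $H_*(\fa,\sM)\ne0$, then the weights $(\lambda_i,c)$, $1\le i\le n$, are integral and are the weights of a line bundle on $\cB$.
\end{lemma}
\begin{proof}
By (P4), and since the groups $G^{\gamma_i}$ are connected, $\Xi$ acts projectively on $\sM$. Let $\hat\Xi$ be the resulting extension of $\Xi$ by $\mathbb G_m$. Its Lie algebra is the direct sum $\fa\oplus\bC$ of Lie algebras. It acts on the pull-back $L$ of $\cO(1)$ under the highest weight map $\cZ\to\bP(\sM)$.

By (P2), a map from $\hat\Xi$ with zero differential is constant. Since $\fa$ is an ideal of $\fa\oplus\bC$, it follows that $\hat\Xi$ normalizes $\fa$. So $\hat\Xi$ acts on $\wedge^\bullet\fa\otimes\sM$ and on its homology, where $\fa$ acts trivially. The orbit map of the line through a nonzero homology class then has zero differential, so $\hat\Xi$ acts on this line by a character. The character is the identity on $\mathbb G_m$ and its derivative kills $\fa$. Its kernel lifts $\Xi$ to $\hat\Xi$, compatibly with the given action of $\fa$.

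By (P1), $L$ descends to $\cB$. Let $(\lambda_i',c')$ be the weights of the descended bundle. Restricting to $\cZ$ shows that $c'=c$, that $\lambda_i'=\lambda_i$ for $i\le s$, and that $\lambda_i'-\lambda_i$ is a character of $\fg^{\gamma_i}$ for $i>s$. By Lemma \ref{weights}, the sum of these characters vanishes on the image of $\fa\to\bigoplus_{i>s}\fg^{\gamma_i}$. This map is onto, so $\lambda_i'=\lambda_i$ for all $i$.
\end{proof}

\subsection{A van Est spectral sequence}
Write $\Xi$ as a union of affine schemes $\Xi^j$ of finite type, and let $H_q(\Xi)=\varinjlim H_q(\Xi^j(\bC),\bC)$ be its singular homology. For a vector space $W$ put $\Omega^\bullet(\Xi;W)=\varprojlim_j\,(\Omega^\bullet(\Xi^j)\otimes W)$, using K\"ahler differentials. Translation identifies the tangent bundle of $\Xi$ with $\Xi\times\fa$. It therefore identifies this complex with the Chevalley--Eilenberg complex $C^\bullet(\fa,\Omega^0(\Xi;W))$.

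\begin{lemma}\label{derham}
There is an isomorphism $H^q(\Omega^\bullet(\Xi;W))\simeq\Hom(H_q(\Xi),W)$, natural in $W$. Translations by elements of $\Xi(\bC)$ act trivially on $H^q(\Omega^\bullet(\Xi;\bC))$.
\end{lemma}
\begin{proof}
Let $A$ be the coordinate ring of $(\Sigma\setminus\Gamma\cdot\vec p)/\Gamma$, and embed $\cG_A$ in $\mathbb A^N_A$. Exhaust $A^N$ by finite dimensional subspaces $V_j$ and take $\Xi^j=\Xi\cap V_j$. Let $\Xi^{j,a}$ be the $a$-th infinitesimal neighborhood of $\Xi^j$ in $V_j$, and let $\Xi^\wedge$ be the union of all the $\Xi^{j,a}$. Since $\cG_A$ is smooth and affine, its formal neighborhood in $\mathbb A^N_A$ retracts onto it. This induces a retraction $\Xi^\wedge\to\Xi$. The straight line homotopy from the retraction to the identity stays in $\Xi^\wedge$. Hence $\Omega^\bullet(\Xi;W)$ is homotopy equivalent to $\varprojlim_{j,a}(\Omega^\bullet(\Xi^{j,a})\otimes W)$.

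Fix $j$. By \cite[Chapter IV, Theorem 1.1]{Ha}, the cohomology of $\varprojlim_a\Omega^\bullet(\Xi^{j,a})$ is the singular cohomology of $\Xi^j(\bC)$, which is finite dimensional. By the Milnor sequence, the tower $H^q(\Omega^\bullet(\Xi^{j,a}))$ has finite dimensional $\varprojlim$ and $\varprojlim^1$. Its terms have at most countable dimension. If such a tower is not Mittag-Leffler, then $\varprojlim^1$ surjects onto the quotient of the completion of one term, along a non-stationary filtration, by that term, and so has uncountable dimension. Our tower is therefore Mittag-Leffler, and is pro-isomorphic to $H^q(\Xi^j(\bC),\bC)$. Pro-isomorphisms are preserved by tensoring with $W$. Passing to the limit over $j$ and $a$ gives the first assertion.

Let $T$ be a smooth connected affine curve mapping to $\Xi$, and pull back a closed form on $\Xi$ by the translation map $\Xi\times T\to\Xi$. Its component in $\Omega^q(\Xi;\cO(T))$ defines an element of $\Hom(H_q(\Xi),\cO(T))$. The pulled back form is closed, so the image of this element in $\Hom(H_q(\Xi),\Omega^1(T))$ is zero. Thus it is constant along $T$. Since $\Xi$ is connected, the second assertion follows.
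\end{proof}

\begin{proposition}\label{vanest}
If $\cL$ has weights $(\lambda_i,c)$, there is a spectral sequence
\[
E_2^{p,q}=\Hom\big(H_q(\Xi),H^p(\cB,\cL)\big)\ \Longrightarrow\ H_{p+q}(\fa,\sM)^* .
\]
The same holds for $\cL=\cO$ and $\sM=\bC$.
\end{proposition}
\begin{proof}
Choose a smooth cover $U\to\cB$ by a disjoint union of affine varieties over which $\cZ\to\cB$ is trivial. The terms $U_p$ of its \v Cech nerve are disjoint unions of smooth affine varieties. Consider the double complex
\[
C^{p,q}=C^q\big(\fa,\,H^0(U_p\times_\cB\cZ,\cL)\big).
\]

Exhaust $\cZ$ by products $Z_j$ of Schubert varieties. The schemes $U_p\times_\cB Z_j$ are disjoint unions of affine schemes, and they form the nerve of a smooth cover of $Z_j$. So $H^0(U_\bullet\times_\cB Z_j,\cL)$ computes $H^*(Z_j,\cL)$, which is finite dimensional and lies in degree $0$ by (P3). The restriction maps between these complexes are surjective. Their limit is thus a resolution of $H^0(\cZ,\cL)$, which equals $\sM^*$ as an $\fa$-module by Lemma \ref{weights}. The total cohomology of $C^{\bullet,\bullet}$ is therefore $H^*(\fa,\sM^*)=H_*(\fa,\sM)^*$.

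On the other hand, a trivialization of the torsor over an affine component $U'$ of $U_p$ identifies the corresponding factor of $C^{p,\bullet}$ with $\Omega^\bullet(\Xi;H^0(U',\cL))$. Its cohomology is $\Hom(H_q(\Xi),H^0(U',\cL))$. This identification does not depend on the trivialization. Indeed, that can be checked at each closed point of the reduced scheme $U'$, where it is the second assertion of Lemma \ref{derham}. So it is compatible with the face maps, and taking cohomology in $p$ gives the stated $E_2$-term.
\end{proof}

\subsection{The homology theorem}

\begin{theorem}\label{homology}
Let $\Gamma$, $\phi$, $\Sigma$ be arbitrary, and let $\sM$ be as in \eqref{module}. Then $H_q(\fa,\bC)\simeq H_q(\Xi)$, and the following hold.
\begin{enumerate}
\item If some $(\lambda_i,c)+\hat\rho$ is non-integral or singular, then $H_*(\fa,\sM)=0$.
\item Otherwise, write $(\lambda_i,c)=w_i\star(\lambda_i^+,c)$ with $\lambda_i^+\in D_{c,\gamma_i}$, and put $\ell=\sum\ell(w_i)$. Then
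\[
H_q(\fa,\sM)\simeq H_{q-\ell}(\fa,\bC)\otimes\sV(\lambda_1^+,\dots,\lambda_n^+)\qquad\text{for all } q .
\]
\end{enumerate}
In particular, if $\lambda_i\in D_{c,\gamma_i}$ for all $i$, then $\sM_\fa\simeq\sV(\lambda_1,\dots,\lambda_n)$ and $H_q(\fa,\sM)\simeq H_q(\fa,\bC)\otimes\sM_\fa$.
\end{theorem}
\begin{proof}
All homology groups here have at most countable dimension, so it suffices to compare their duals. The first assertion is Proposition \ref{vanest} combined with Theorem \ref{vanishing} for $\cL=\cO$.

Suppose that some line bundle $\cL$ has weights $(\lambda_i,c)$. By Corollary \ref{bott}, the spectral sequence is zero in case (1). In case (2) its only nonzero column is $p=\ell$, where $H^\ell(\cB,\cL)\simeq H^0(\cB,\cL^+)$. Proposition \ref{vanest} for $\cL^+$, with $s=n$ and in degree $0$, identifies this finite dimensional space with the dual of $\sV(\lambda_1^+,\dots,\lambda_n^+)$. This proves the theorem in this case.

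If there is no such $\cL$, then $H_*(\fa,\sM)=0$ by Lemma \ref{descent}. In case (2) there is then no line bundle with weights $(\lambda_i^+,c)$ either, because each simple root is the weight of a line bundle. So $\sV(\lambda_1^+,\dots,\lambda_n^+)=0$ by the same lemma.
\end{proof}

\begin{corollary}\label{conjecture}
Let $\sigma$ be any automorphism of $\fg$ of finite order $m$. Let $\lambda\in D_{c,\sigma}$, $\mu\in D_{c,\sigma^{-1}}$ and $\nu_1,\dots,\nu_r\in D_c$, and let $z_1,\dots,z_r\in\bC^*$ have distinct $m$-th powers. Then, for $q\ge1$, the $\fg^\sigma$-module $V(\mu)^*$ does not occur in
\[
H_q\big((t^{-1}\fg[t^{-1}])^\sigma,\ \sH_c(\lambda)\otimes V(\nu_1)_{z_1}\otimes\cdots\otimes V(\nu_r)_{z_r}\big).
\]
In particular, Conjecture 5.6 of \cite{HK2} is true. The Kac--Walton formula and the three-point Verlinde formula \cite[Theorems 5.7 and 6.5]{HK2} hold unconditionally.
\end{corollary}
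\begin{proof}
Take $\Gamma=\la\sigma\ra$ acting on $\Sigma=\bP^1$, with $s=1$ and $p_1=0$. Put $V(\mu)$ at $\infty$ and $V(\nu_j)$ at $z_j$. Then $\fa=\fg^\sigma\ltimes\fu$ with $\fu=(t^{-1}\fg[t^{-1}])^\sigma$. The reductive algebra $\fg^\sigma$ acts semisimply on $\wedge^\bullet\fu\otimes\sM$, so
\[
H_*(\fa,\sM)\simeq H_*(\fg^\sigma,\bC)\otimes H_*(\fu,\sM)^{\fg^\sigma}.
\]
Rescaling $t^{-1}$ contracts $\Xi$ onto the connected reductive group $G^\sigma$. Thus $H_*(\Xi)\simeq H_*(\fg^\sigma,\bC)$, a nonzero finite dimensional space. By Theorem \ref{homology}, the total dimension of $H_*(\fu,\sM)^{\fg^\sigma}$ is $\dim\sM_\fa$. This is already the dimension of its part of degree $0$. Since $\fu$ acts trivially on $V(\mu)_\infty$, the assertion follows. The conjecture is the case where $r=1$ and $\sigma$ is standard, for which $D_{c,\sigma}=D_{c,\sigma^{-1}}$.
\end{proof}

\section{Verlinde formula for diagram automorphisms}

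\subsection{The basic cases}
Fix a pinning of $\fg$, with Cartan subalgebra $\fh$ and maximal torus $T$, and regard $\Out(\fg)$ as the group of diagram automorphisms. Put $k=c+\check h$ and
\[
T_c=\{t\in T:\alpha(t)^k=1\text{ for all long roots }\alpha\},\qquad t_\mu=\exp\big(2\pi\ii(\mu+\rho)/k\big)\quad(\mu\in D_c).
\]
Let $\sigma$ be the standard automorphism attached to $\tau\in\Out(\fg)$ in \cite[\S5.1]{HK2}. It equals $\tau$, except for $\tau\ne1$ in type $A_{2r}$, where $\sigma=\tau\,\ii^{\ad h}$ has order $4$. Write $\lambda\mapsto\lambda^\dagger$ for the bijection $D_{c,\tau}\simeq D_{c,\sigma}$, which is the identity if $\sigma=\tau$. Let $\Delta_\sigma$ be the product of $e^\alpha-1$ over the roots of $\fg^\sigma$, and let $\chi_{\lambda^\dagger}$ be the character of the $\fg^\sigma$-module $V(\lambda^\dagger)$. For $\lambda\in D_{c,\tau}$ and $\mu$ in the set $D_c^\tau$ of $\tau$-fixed weights, put
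\begin{equation}\label{S}
S^\tau_\lambda(\mu)=\Big(\frac{\Delta_\sigma(t_\mu)}{|T_c^\tau|}\Big)^{1/2}\chi_{\lambda^\dagger}(t_\mu),
\end{equation}
where the square root is positive. We omit $\tau$ when $\tau=1$. By \cite[Theorem 6.2, Lemma 6.7]{HK2}, $S^\tau$ is a square unitary matrix. Also $S^{\tau^{-1}}_{\lambda^*}=\overline{S^\tau_\lambda}$, where $*$ denotes the dual weight.

For the cyclic cover of $\bP^1$ with ramification types $(\tau,\tau^{-1},1)$, Corollary \ref{conjecture} and \cite[Theorem 6.5]{HK2} give
\begin{equation}\label{basic}
\dim\sV(\lambda,\lambda',\nu)=\sum_{\mu\in D_c^\tau}S^\tau_\lambda(\mu)\,S^{\tau^{-1}}_{\lambda'}(\mu)\,\chi_\nu(t_\mu).
\end{equation}
For $\tau=1$ this is the classical formula. In type $A_{2r}$ one passes from $\sigma$ to $\tau$ by conjugating with $t^h$, which is regular at the third point. The diagram $A_{2r}^{(2)}$ has no symmetry, so the resulting identifications of weights at $0$ and $\infty$ are the ones above.

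\subsection{Reduction via degenerations}

\begin{proposition}[cf.\ \cite{DM}]\label{diagram}
Let $\Gamma\subset\Out(\fg)$ act by diagram automorphisms, and let $\lambda_i\in D_{c,\gamma_i}$ for $1\le i\le n$. Then
\[
\dim\sV(\lambda_1,\dots,\lambda_n)=\sum_{\mu\in D_c^\Gamma}S_0(\mu)^{2-2\bar g-n}\prod_{i=1}^nS^{\gamma_i}_{\lambda_i}(\mu).
\]
\end{proposition}
\begin{proof}
Call the two sides $N$ and $F$. We allow $\Sigma$ to be disconnected. If $\bar\Sigma$ is connected, define $F$ by summing over the locally constant equivariant maps $f:\Sigma\to D_c$, with $f(p_i)$ as the argument of the $i$-th factor. In general take the product over the components of $\bar\Sigma$. Both $N$ and $F$ are unchanged if we add an unramified point of weight $0$, or move a marked point with its weight within its orbit. They are also unchanged if we replace $\Sigma$ by a component containing all marked points and $\Gamma$ by the stabilizer of that component.

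Since $\Gamma$ preserves a Borel subalgebra, the factorization and local freeness theorems \cite[Theorems 5.4 and 8.9]{HK1} apply. They show that $N$ is constant in families and satisfies the following \emph{cutting rule}. Pinch a simple loop in $\bar\Sigma$ which avoids the marked points, and normalize. Then $N$ is the sum over $\nu$ of the numbers $N$ of the new curve, with weights $\nu$ and $\nu^*$ on the two branches of a node. (Points of weight $0$ can be added to keep the curves stable.) The function $F$ satisfies the same rule, because $S^\tau$ is unitary.

It therefore suffices to treat connected covers of $\bP^1$ with three marked points. As $\Gamma\subset S_3$, the orders of the ramification types are $(r,r,1)$, $(2,2,3)$ or $(3,3,3)$. The first case is \eqref{basic}. In the others $\fg=D_4$.

\smallskip
\emph{Type $(2,2,3)$.} Here $\Gamma=S_3$ and $\Sigma=\bP^1$, and this cover is unique up to isomorphism. We have $D_c^{\gamma_3}=D_c^\Gamma$ and $\fg^{\gamma_3}=\fg^\Gamma=G_2$. Expand
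\[
N(\lambda_1,\lambda_2,\lambda_3)=\sum_{\mu_1,\mu_2,\mu_3}a(\mu_1,\mu_2,\mu_3)\prod_jS^{\gamma_j}_{\lambda_j}(\mu_j).
\]
Add an unramified point of weight $\nu$, move it close to $p_i$, and cut around the two points. By \eqref{basic}, the effect is to multiply $a(\mu_1,\mu_2,\mu_3)$ by $\chi_\nu(t_{\mu_i})$. The result cannot depend on $i$, and the $\chi_\nu$ separate the points $t_\mu$. So $a$ is supported on $\mu_1=\mu_2=\mu_3$, and for some function $\varepsilon$,
\[
N(\lambda_1,\lambda_2,\lambda_3)=\sum_{\mu\in D_c^\Gamma}\varepsilon(\mu)\,S_0(\mu)^{-1}\prod_jS^{\gamma_j}_{\lambda_j}(\mu).
\]

On the maximal torus of $G_2$, the roots of $D_4$, $B_3$, $G_2$ restrict to each long root once, and to each short root $3,2,1$ times respectively. The corresponding groups $T_c^\tau$ have orders $4k^4$, $2k^3$, $k^2$. Hence $S_0^{\gamma_1}S_0^{\gamma_2}=S_0S_0^{\gamma_3}$ on $D_c^\Gamma$, and
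\[
N(0,0,\lambda)=\sum_\mu\varepsilon(\mu)\,S_0^{\gamma_3}(\mu)\,S^{\gamma_3}_\lambda(\mu).
\]
To bound the left side, use Theorem \ref{homology} to keep $p_3$ as the only puncture. Since $H^1(\Sigma,\cO_\Sigma)=0$, we have $\fg(\cK)^{\gamma_3}=\fa+\fg(\cO)^{\gamma_3}$. So the covacua are a quotient of $V(\lambda)_{G_2}$, and $N(0,0,\lambda)\le\delta_{\lambda,0}$. By unitarity, $\varepsilon$ is identically $0$ or identically $1$.

Consider now the four-point cover with monodromy $(x,y,y,x)$, where $x\ne y$ are transpositions, and with all weights $0$. Cutting around the middle two points gives pieces of type $(2,2,1)$, so $N=F>0$. Cutting around the first two gives pieces of type $(2,2,3)$. Therefore $\varepsilon=1$.

\smallskip
\emph{Type $(3,3,3)$.} The monodromy is $(\tau,\tau,\tau)$ for a $3$-cycle $\tau$. Write $\tau=xy$ with transpositions $x,y$, and take the $S_3$-cover with monodromy $(x,y,\tau,\tau)$. Cutting around the middle two points gives pieces of type $(2,2,3)$, so $N=F$ for this cover. Cutting around the first two then gives
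\[
\sum_\nu F_{(2,2,3)}(\lambda_1,0,\nu^*)\,(N-F)_{(3,3,3)}(\nu,\lambda_3,\lambda_4)=0\qquad\text{for all }\lambda_1 .
\]
The matrices $S^x$ and $S^{\tau}$ are invertible and $S_0^y/S_0$ has no zero. So the matrix $F_{(2,2,3)}(\lambda_1,0,\nu^*)$ has linearly independent columns, indexed by $\nu$. Thus $N=F$ in type $(3,3,3)$.
\end{proof}

\section{Verlinde formula for general $\Gamma$-curves}

\subsection{Loops in the adjoint group}
Let $\gamma\in\Aut(\fg)$ satisfy $\gamma^m=1$, and let $\tau$ be its image in $\Out(\fg)$. Suppose that $f\in G_{\rm ad}(\cK)$ satisfies $f(\epsilon t)=\gamma f(t)\tau^{-1}$. As in \cite[\S3.2]{HK2}, it defines an isomorphism
\[
\hAd_f:\hat L(\fg,\tau)\to\hat L(\fg,\gamma),\qquad x\mapsto\Ad_fx+\tfrac1m\Res\la f^{-1}df,x\ra\,C,\quad C\mapsto C .
\]
For a module $\sH$ we write $f^*\sH$ for its pull-back.

Take $\gamma=\tau$, and let $Z_\tau$ be the group of coinvariants of $\tau$ in $Z$. A loop $g\in G_{\rm ad}(\cK)^\tau$ lifts to a point $\hat g$ of $G$ over the field of Puiseux series. Let $t\mapsto\epsilon t$ act on this field by $t^a\mapsto e^{2\pi\ii a/m}t^a$. Then
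\[
\hat g(\epsilon t)=\zeta(g)\,\tau(\hat g(t))\qquad\text{with }\zeta(g)\in Z .
\]
The class of $\zeta(g)$ in $Z_\tau$ does not depend on the lift, and it is multiplicative in $g$. For $\mu\in D_c$ and $z\in Z$, let $\mu(z)$ be the scalar by which $z$ acts on $V(\mu)$.

\begin{lemma}\label{current}
We have $g^*\sH_c(\lambda)\simeq\sH_c(\lambda')$, where
\[
S^\tau_{\lambda'}(\mu)=\mu(\zeta(g))\,S^\tau_\lambda(\mu)\qquad\text{for all }\mu\in D_c^\tau .
\]
\end{lemma}
\begin{proof}
We may take $m$ to be the order of $\tau$. If $\zeta(g)$ is trivial in $Z_\tau$, we can choose $\hat g$ with $\hat g(\epsilon t)=\tau(\hat g(t))$. Then $\hat g\in G(\cK)^\tau$, and $\lambda'=\lambda$ by (P4). This settles the case $\tau\ne1$ in type $A_{2r}$, where $Z_\tau$ is trivial. From now on $\sigma=\tau$.

For a coweight $\xi$, the loop $g_\xi=\prod_{j=0}^{m-1}(\epsilon^{-j}t)^{\tau^j\xi}$ lies in $G_{\rm ad}(\cK)^\tau$. Replacing $\log t$ by $\log t+2\pi\ii/m$ shows that $\zeta(g_\xi)=\exp(2\pi\ii\xi)$. These elements exhaust $Z$, so we may assume $g=g_\xi$.

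The map $\hAd_g$ sends $h\in\fh^\tau$ to $h+\la\xi,h\ra C$. So pull-back translates weights of level $l$ by $l\la\xi,\cdot\ra$. Composed with a suitable element of the affine Weyl group, this translation permutes the simple roots. The composite fixes $\hat\rho$ and carries $(\lambda,c)$ to $(\lambda',c)$. Thus
\[
\lambda'+\rho_\tau=w\big(\lambda+\rho_\tau+k\la\xi,\cdot\ra+k\beta\big),
\]
where $\rho_\tau$ is the half sum of the positive roots of $\fg^\tau$, $w$ lies in its Weyl group, and $\beta$ is an integral combination of restrictions of long roots of $\fg$. Insert this in the Weyl character formula at $t_\mu$. The term $k\beta$ contributes $1$, since $t_\mu\in T_c$. The Weyl conjugates of $\xi$ differ from $\xi$ by elements of the coroot lattice. We obtain
\[
S^\tau_{\lambda'}(\mu)=\det(w)\,e^{2\pi\ii\rho(\xi)}\,e^{2\pi\ii\mu(\xi)}\,S^\tau_\lambda(\mu).
\]
Finally, $S^\tau_\lambda(0)>0$ for every $\lambda\in D_{c,\tau}$. Indeed, the Weyl denominator formula expresses $\chi_\lambda(t_0)$ as a product of ratios of sines of angles in $(0,\pi)$. Taking $\mu=0$ gives $\det(w)e^{2\pi\ii\rho(\xi)}=1$.
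\end{proof}

\subsection{The dimension formula}\label{final}
Return to an arbitrary $\phi$ and to the points $p_1,\dots,p_n$. Let $\psi:\Gamma\to\Out(\fg)$ be the induced homomorphism and put $\tau_i=\psi(\gamma_i)$. By \cite[\S2.1 and Lemma 3.2]{HK2}, we can choose $\kappa_i\in G$ and a $\tau_i$-fixed coweight $h_i$ such that
\[
\hat\gamma_i:=\kappa_i\exp(2\pi\ii h_i/m_i)\,\tau_i\,\kappa_i^{-1}\ \in\ G\rtimes\Out(\fg)
\]
lifts $\phi(\gamma_i)$. Put $f_i=\kappa_it^{h_i}$. For $\lambda_i\in D_{c,\gamma_i}$, define $\bar\lambda_i\in D_{c,\tau_i}$ by $f_i^*\sH_c(\lambda_i)\simeq\sH_c(\bar\lambda_i)$. This is the bijection of weights used in \cite{HK2}.

Let $\Sigma^\circ$ be the complement of the orbits of $p_1,\dots,p_n$, and let $\mathbb U$ be its universal cover. Let $\Pi$ be the deck group of $\mathbb U$ over $\Sigma^\circ/\Gamma$. Choose a component of the preimage in $\mathbb U$ of a small punctured disc around $p_i$. Let $\eta_i\in\Pi$ be the element acting on it by $\log t\mapsto\log t+2\pi\ii/m_i$. Then $\eta_i$ maps to $\gamma_i$. Since $\Pi$ is free, $\phi$ lifts to a homomorphism $\hat\phi:\Pi\to G\rtimes\Out(\fg)$. Define
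\begin{equation}\label{z}
z=\prod_{i=1}^n\hat\phi(\eta_i)\,\hat\gamma_i^{-1}\ \in\ Z .
\end{equation}
The class of $z$ in the group of coinvariants $Z_\Gamma$ does not depend on $\hat\phi$. Indeed, two lifts differ by a crossed homomorphism $\Pi\to Z$. It induces a homomorphism $\Pi\to Z_\Gamma$, and $\prod\eta_i$ is trivial in the abelianization of $\Pi$. Thus $\mu(z)$ is well defined for $\mu$ in the set $D_c^\Gamma$ of $\Gamma$-fixed weights.

\begin{theorem}\label{dimension}
Let $\Gamma$ be any finite group and $\phi:\Gamma\to\Aut(\fg)$ any homomorphism. Let $(\Sigma,\vec p)$ be any smooth connected $s$-pointed $\Gamma$-curve, with weights $\lambda_i\in D_{c,\gamma_i}$ for $i\le s$. Let $p_{s+1},\dots,p_n$ represent the unmarked ramified orbits, and put $\lambda_i=0$ for $i>s$.

If $0\notin D_{c,\gamma_i}$ for some $i>s$, then $\sV_{\Sigma,\Gamma,\phi}(\vec p,\vec\lambda)=0$. Otherwise, with $S^\tau$ as in \eqref{S} and $z$ as in \eqref{z},
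\[
\dim\sV_{\Sigma,\Gamma,\phi}(\vec p,\vec\lambda)=\sum_{\mu\in D_c^\Gamma}\mu(z)\,S_0(\mu)^{2-2\bar g-n}\prod_{i=1}^nS^{\tau_i}_{\bar\lambda_i}(\mu).
\]
\end{theorem}
\begin{proof}
By \eqref{coroot}, the weight $(0,c)$ is nonnegative on the simple coroots. So if $0\notin D_{c,\gamma_i}$, it is non-integral, and Theorem \ref{homology}(1) gives the first assertion. In the remaining case, the same theorem lets us assume that $s=n$.

By \cite[Lemma 3.1]{HK2}, a consequence of Heinloth's uniformization theorem, there is a regular map $F:\Sigma^\circ\to G_{\rm ad}$ with
\[
F(\gamma p)=\phi(\gamma)F(p)\psi(\gamma)^{-1}.
\]
Let $\tilde\Sigma=\Sigma/\ker\psi$. It is a $\psi(\Gamma)$-curve with ramification types $\tau_i$. Conjugation by $F$ identifies the algebra $\fa_n$ of $\tilde\Sigma$ with that of $\Sigma$. For $x$ in the former, the residues of the invariant form $\la F^{-1}dF,x\ra$ add up to zero. So this identification is compatible with the local isomorphisms $\hAd_F$. Hence $\sV(\lambda_1,\dots,\lambda_n)$ is the space of covacua on $\tilde\Sigma$ of the modules $F^*\sH_c(\lambda_i)$.

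Near $p_i$ write $F=f_ig_i$. Then $g_i\in G_{\rm ad}(\cK)^{\tau_i}$ and $F^*\sH_c(\lambda_i)\simeq g_i^*\sH_c(\bar\lambda_i)$. Proposition \ref{diagram} and Lemma \ref{current} now give the stated formula, with $\prod\zeta(g_i)$ in place of $z$.

It remains to compute $\zeta(g_i)$. Lift $F$ to $\hat F:\mathbb U\to G$. For $\eta\in\Pi$, the element
\[
\hat\phi(\eta)=\hat F(\eta v)\,\psi(\eta)\,\hat F(v)^{-1}
\]
lifts $\phi(\eta)$, so it does not depend on $v\in\mathbb U$. This defines a homomorphism $\hat\phi$, which we may use in \eqref{z}. The lift $\hat f_i=\kappa_i\exp(h_i\log t)$ satisfies $\hat f_i(\eta_iv)=\hat\gamma_i\hat f_i(v)\tau_i^{-1}$. Therefore $\hat g_i=\hat f_i^{-1}\hat F$ satisfies
\[
\hat g_i(\eta_iv)=\tau_i\,\hat f_i(v)^{-1}\,\hat\gamma_i^{-1}\hat\phi(\eta_i)\,\hat F(v)\,\tau_i^{-1}=\hat\phi(\eta_i)\hat\gamma_i^{-1}\cdot\tau_i(\hat g_i(v)).
\]
So $\zeta(g_i)=\hat\phi(\eta_i)\hat\gamma_i^{-1}$, and the product of these elements is $z$.
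\end{proof}

\begin{example}\label{example}
Let $\Sigma$ be an elliptic curve and let $\Gamma\simeq(\bZ/2)^2$ act by translations. Let $\Gamma$ act on $\fg=\mathfrak{sl}_2$ through the Pauli matrices, as in the model of \cite{KT}. Mark one point, with weight $0$, and take $h_1=0$. Then $\eta_1$ is the commutator of two generators of $\Pi$ whose lifts to $SL_2$ anticommute. So $z=-1$, and Theorem \ref{dimension} gives
\[
\dim\sV=\sum_{j=0}^c(-1)^j\in\{0,1\}.
\]
The bound $\dim\sV\le1$ can also be seen directly. We have $(H^1(\Sigma,\cO_\Sigma)\otimes\fg)^\Gamma=0$, so $\fg(\cK)=\fa+\fg(\cO)$, and the highest weight vector spans $\sV$. On the other hand, \cite[Corollary 3.4 and Theorem 6.9]{HK2} would give $c+1$. The discrepancy arises in the proof of \cite[Theorem 3.3]{HK2}, where (P4) is applied to loops in $G_{\rm ad}$ that need not lift to $G$. Lemma \ref{current} describes the effect of such loops.
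\end{example}

\begin{remark}
Suppose that $s=n$ and that $\psi(\Gamma)$ is cyclic, with generator $\tau$ and standard automorphism $\sigma$. Suppose that exactly $2a$ of the $\tau_i$ are nontrivial. Writing $\Delta=\Delta_1$, Theorem \ref{dimension} becomes
\[
\dim\sV=\frac{|T_c|^{\bar g-1+a}}{|T_c^\tau|^a}\sum_{\mu\in D_c^\tau}\mu(z)\,\frac{\Delta_\sigma(t_\mu)^a}{\Delta(t_\mu)^{\bar g-1+a}}\prod_{i=1}^n\chi_{\bar\lambda_i^\dagger}(t_\mu).
\]
This is the expression of \cite[Theorem 6.9]{HK2} whenever $z$ is trivial in $Z_\Gamma$. That is the case, for example, if $\Gamma$ acts by diagram automorphisms and we take $\kappa_i=1$ and $h_i=0$. In general, for $\mu\in D_c^\Gamma$ the module $V(\mu)$ is a projective representation of $\Gamma$, and $\mu(z)$ records its $2$-cocycle relative to the lifts $\hat\gamma_i$, as anticipated in \cite[Remark 1.3]{DM}.
\end{remark}

\begin{thebibliography}{KNR}
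\bibitem[AB]{AB} M. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Phil. Trans. Roy. Soc. London A 308 (1983).
\bibitem[BP]{BP} V. Balaji and Y. Pandey, \emph{Conformal blocks, parahoric torsors and Borel--Weil--Bott}, arXiv:2506.17573.
\bibitem[BS]{BS} V. Balaji and C. S. Seshadri, \emph{Moduli of parahoric $\cG$-torsors on a compact Riemann surface}, J. Algebraic Geom. 24 (2015).
\bibitem[Bo]{Bo} J.-F. Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. 88 (1987).
\bibitem[D]{D} C. Damiolini, \emph{On equivariant bundles and their moduli spaces}, C. R. Math. Acad. Sci. Paris 362 (2024).
\bibitem[DH]{DH} C. Damiolini and J. Hong, with an appendix by S. Gao, \emph{Line bundles on the moduli stack of parahoric bundles}, arXiv:2412.08826.
\bibitem[De]{De} M. Demazure, \emph{A very simple proof of Bott's theorem}, Invent. Math. 33 (1976).
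\bibitem[DM]{DM} T. Deshpande and S. Mukhopadhyay, \emph{Crossed modular categories and the Verlinde formula for twisted conformal blocks}, Cambridge J. Math. 11 (2023); arXiv:1909.10799.
\bibitem[Ha]{Ha} R. Hartshorne, \emph{On the De Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES 45 (1975).
\bibitem[He]{He} J. Heinloth, \emph{Uniformization of $\cG$-bundles}, Math. Ann. 347 (2010).
\bibitem[HK1]{HK1} J. Hong and S. Kumar, \emph{Conformal blocks for Galois covers of algebraic curves}, Compositio Math. 159 (2023), and its erratum.
\bibitem[HK2]{HK2} J. Hong and S. Kumar, \emph{Twisted conformal blocks and their dimension}, arXiv:2207.09578.
\bibitem[HK3]{HK3} J. Hong and S. Kumar, \emph{Lie algebra cohomology of the positive part of twisted affine Lie algebras}, arXiv:2302.11105.
\bibitem[Ku1]{Ku1} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.
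\bibitem[Ku2]{Ku2} S. Kumar, \emph{Conformal blocks, generalized theta functions and the Verlinde formula}, Cambridge University Press, 2022.
\bibitem[KNR]{KNR} S. Kumar, M. S. Narasimhan and A. Ramanathan, \emph{Infinite Grassmannians and moduli spaces of $G$-bundles}, Math. Ann. 300 (1994).
\bibitem[KT]{KT} G. Kuroki and T. Takebe, \emph{Twisted Wess--Zumino--Witten models on elliptic curves}, Comm. Math. Phys. 190 (1997).
\bibitem[Lu]{Lu} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).
\bibitem[NR]{NR} M. S. Narasimhan and T. R. Ramadas, \emph{Factorisation of generalised theta functions I}, Invent. Math. 114 (1993).
\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. 219 (2008).
\bibitem[So]{So} C. Sorger, \emph{On moduli of $G$-bundles on a curve for exceptional $G$}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).
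\bibitem[SZ]{SZ} X. Sun and M. Zhou, \emph{Globally $F$-regular type of moduli spaces and Verlinde formula}, arXiv:1802.08392.
\bibitem[T1]{T1} C. Teleman, \emph{Lie algebra cohomology and the fusion rules}, Comm. Math. Phys. 173 (1995).
\bibitem[T2]{T2} C. Teleman, \emph{Borel--Weil--Bott theory on the moduli stack of $G$-bundles over a curve}, Invent. Math. 134 (1998).
\bibitem[T3]{T3} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).
\bibitem[Zh]{Zh} X. Zhu, \emph{On the coherence conjecture of Pappas and Rapoport}, Ann. of Math. 180 (2014).
\end{thebibliography}

\end{document}
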